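\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\DeclareMathOperator{\sign}{sign}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{remark}[teo]{Remark}
\newtheorem{defin}{Definition}
\newtheorem{question}{Question}

\begin{document}
\title[Algebraic knots and cables of the figure-eight knot]{Concordance of algebraic knots and of cables of the figure-eight knot}
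\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify up to concordance the knots which are obtained from the unknot and the figure-eight knot by cabling and connected sum. The classification is the same in the smooth and in the topological category, and such a knot is topologically slice only if it is ribbon. As a consequence, algebraic knots are linearly independent in the concordance group, which answers a question asked by Rudolph in 1976. A second consequence is that the $(2,1)$-cable of the figure-eight knot is not topologically slice. The obstruction we use comes from the $G$-signature theorem, applied to Heisenberg covers of the exterior of a slice disk.
\end{abstract}

\maketitle

\section{Introduction}

Two knots in $\mathbb{S}^3$ are \emph{concordant} if they cobound an annulus in $\mathbb{S}^3\times[0,1]$, and a knot is \emph{slice} if it bounds a disk in $\mathbb{D}^4$. The surfaces can be required to be smooth or just locally flat. Accordingly, connected sum gives rise to two Abelian groups, the \emph{smooth} and the \emph{topological concordance group}, denoted by $\mathcal{C}$ and $\mathcal{C}^{top}$. In both of them the inverse of $K$ is represented by $-K$, the mirror image of $K$ with reversed orientation.

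Much of what is known about $\mathcal{C}$ comes from homomorphisms such as the signatures and the slice-torus invariants (\cite{Livingston}), and from their values on satellites. However, these tools miss a good deal even on the simplest satellites, the cables. Cavallo and Collari (\cite{CavalloCollari}), extending a result of Kawamura for knots, proved that on a non-split positive link every slice-torus link invariant is determined by the genus and the number of components. Moreover, the signatures of a cable are the sum of a term which comes from the pattern and a term which comes from the companion (\cite{Litherland}). Two old problems show the extent of the difficulty.

The first one concerns \emph{algebraic knots}, that is, the links of irreducible singular points of complex plane curves. Rudolph (\cite{Rudolph}) asked whether they are linearly independent in $\mathcal{C}$. Litherland (\cite{Litherland}) proved that torus knots are, but Livingston and Melvin (\cite{LivingstonMelvin}) found non-trivial combinations of algebraic knots which are algebraically slice. Miyazaki (\cite{Miyazaki}) showed that no non-trivial combination is ribbon, so that a negative answer would disprove the slice-ribbon conjecture. The strongest earlier results known to us are due to Hedden, Kirk and Livingston (\cite{HKL}) and to Conway, Kim and Politarczyk (\cite{CKP}). They use metabelian invariants, and concern families in which all the winding numbers are equal to a fixed prime power and the last cabling parameter is a prime.

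The second problem concerns the figure-eight knot $E$. Kawauchi (\cite{Kawauchi}, see also \cite{ALevine}) showed that the cables $E_{p,1}$ bound smooth disks in a rational homology ball, and asked whether $E_{2,1}$ is slice. This knot is not ribbon (\cite{Miyazaki}), and Dai, Kang, Mallick, Park and Stoffregen (\cite{DKMPS}) proved that it is not smoothly slice. The other cables were treated in \cite{HKPS, KPT}. These proofs rely on Floer theory, and do not apply to locally flat disks.

In this paper we answer Rudolph's question, and Kawauchi's question in the topological category, by means of a single theorem. Denote by $\mathcal{G}$ the smallest class of knots which contains the unknot and $E$, and is closed under connected sum and under the cabling operations $J\mapsto J_{p,q}$. Here $p\geq 2$ is the winding number and $q$ is coprime with $p$. The knots which can be built without using $E$ are the \emph{graph knots}; they are precisely the knots whose exterior has no hyperbolic piece (\cite{Gordon}). We record the construction of a knot in $\mathcal{G}$ as follows.

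\begin{defin}\label{def:forest}
A \emph{cabling forest} is a finite rooted forest $\T$ with two kinds of vertices:
\begin{itemize}
\item[$\triangleright$] \emph{cable vertices} $v$, labelled by coprime integers $(p_v,q_v)$ with $p_v\geq 2$, and with $|q_v|>p_v$ if $v$ is a leaf;
\item[$\triangleright$] \emph{figure-eight vertices}, which are leaves and have no label.
\end{itemize}
The knot $K(v)$ is $E$ for a figure-eight vertex. For a cable vertex it is the $(p_v,q_v)$-cable of the sum of the knots $K(u)$, where $u$ runs over the children of $v$. The knot $K(\T)$ is the sum of the knots associated to the roots. Empty sums are unknots.

The \emph{opposite} of a forest is obtained by changing the sign of every $q_v$. Two distinct vertices are \emph{siblings} if they have the same parent or are both roots. We say that $\T$ is \emph{reduced} if no two siblings are the roots of opposite subtrees.
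\end{defin}

Opposite trees describe knots $J$ and $-J$. Thus, a forest is reduced when no sum $J\#-J$ appears at any stage of the construction. Our main result says that there are no other cancellations.

\begin{teo}\label{teo:main}
Let $\T$ be a non-empty reduced cabling forest. Then $K(\T)$ does not bound a locally flat disk in any $\Z/2$-homology $4$-ball. If $\T$ has no figure-eight vertices, then $K(\T)$ does not bound a locally flat disk in any rational homology $4$-ball.
\end{teo}

The forests of iterated torus knots are paths, and we obtain a positive answer to Rudolph's question, with no restriction on the parameters.

\begin{teo}\label{teo:rudolph}
The algebraic knots are linearly independent in $\mathcal{C}^{top}$, and hence in $\mathcal{C}$. The same holds for any set of non-trivial iterated torus knots which does not contain both a knot and its mirror image.
\end{teo}

For the cables of the figure-eight knot we get the following.

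\begin{teo}\label{teo:eight}
The knots $E_{p,q}$, with $p\geq2$ and $q\geq 1$, are linearly independent in $\mathcal{C}^{top}$. In particular, $E_{2,1}$ is not topologically slice, and the knots which bound smooth disks in rational homology balls span a subgroup of $\mathcal{C}^{top}$ of infinite rank.
\end{teo}

More generally, the slice-ribbon conjecture holds in the class $\mathcal{G}$, and concordance in this class is completely understood.

\begin{teo}\label{teo:classification}
A knot in $\mathcal{G}$ is topologically slice if and only if it is ribbon. Each knot in $\mathcal{G}$ is topologically concordant to $K(\T)$ for exactly one reduced forest $\T$, and the concordance can be chosen to be smooth. The subgroups of $\mathcal{C}$ and $\mathcal{C}^{top}$ spanned by $\mathcal{G}$ are both isomorphic to $\Z/2\oplus\Z^\infty$. The first summand is generated by $E$, and a basis of the second is given by the reduced trees whose root is a cable vertex with $q>0$.
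\end{teo}

Let us say a few words on the proof. Away from the figure-eight pieces, a power of the monodromy of $K(\T)$ is a product of Dehn twists along separating curves. If a product of twists along disjoint curves extends over a $3$-manifold, then the curves bound disks or cobound annuli (\cite{McCullough}). We prove a homological substitute for this fact, which holds in the exterior of any slice disk. Each curve defines a central element in a two-step nilpotent quotient of the fundamental group of the infinite cyclic cover, and the twists cancel among the curves which define the same non-trivial element, up to inversion. This element determines a skew-symmetric form on a Lagrangian subspace of the cohomology of the fibre. An argument of linear algebra then shows that the curves cancel in pairs, and that the pairing respects the forest.

The use of signatures of covers whose deck group has prime-power order goes back to Casson and Gordon (\cite{CassonGordon}), and to J.~Levine (\cite{JLevine}) and Cha (\cite{Cha}) for non-Abelian groups. The $G$-signature theorem was applied to the cobordism of surface diffeomorphisms by Edmonds and Ewing (\cite{EdmondsEwing}, cf.\ \cite{Bonahon}), and signature defects of twists along separating curves were studied in \cite{CHH}. The control of nilpotent quotients through second homology is an idea of Stallings (\cite{Stallings}).

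\section{Cabling forests}\label{sec:forests}

In this section we show that every knot in $\mathcal{G}$ is concordant to the knot of a reduced forest. Afterward, we describe the monodromy of the zero-surgery in terms of the forest.

\subsection{Definitions and first properties}

The knots in $\mathcal{G}$ are invertible, $-E=E$, and $-(J_{p,q})=(-J)_{p,-q}$. Hence the opposite of $\T$ describes $-K(\T)$.

\begin{lemma}\label{lemma:reduction}
For each $K\in\mathcal{G}$ there are a reduced forest $\T$ and a smooth concordance from $K(\T)$ to $K$ without local maxima.
\end{lemma}
\begin{proof}
The construction of $K$ is recorded by a forest as in Definition \ref{def:forest}, except that a cable leaf may have $|q|<p$. If $|q|=1$ such a leaf describes the unknot, and we delete it. Otherwise we relabel it, using the symmetry of torus knots in their two parameters. If two siblings are the roots of opposite subtrees, we delete both subtrees. The knot $J\#-J$ is ribbon, and concordances without local maxima are preserved by sums and by cabling. So there is such a concordance from the new knot to the old one. Each deletion decreases the number of vertices, and the procedure ends with a reduced forest.
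\end{proof}

Fix a non-empty cabling forest $\T$. The \emph{prime branch} of a vertex $v$, also denoted by $v$, is the tree made of $v$ and its descendants. If $v$ is not a leaf, the forest made of its strict descendants is the \emph{inner branch} of $v$. It is a prime branch if $v$ has only one child, and otherwise we call it a \emph{composite branch}. A \emph{branch} is a prime or a composite branch, and two branches are always nested or disjoint. To a branch $e$ we associate the numbers
\[
a_e=\begin{cases}\frac{1}{p_vq_v}& \text{if $e$ is the prime branch of a cable vertex $v$,}\\ 0&\text{otherwise,}\end{cases}
\]
\[
b_e=\begin{cases}\frac{p_v}{q_v}& \text{if $e$ is the inner branch of a vertex $v$,}\\ 0&\text{otherwise,}\end{cases}
\]
and the \emph{twist} $\delta_e=a_e-b_e$.

\begin{remark}\label{rem:twist}
Since $p_v\geq2$ is coprime with $q_v$, a non-zero $b_e$ is never equal to $\pm a_f$, for any branch $f$. In particular, inner branches have non-zero twist, and $\delta_e=0$ is only possible when $e$ is a figure-eight vertex.
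\end{remark}

\subsection{The monodromy of the zero-surgery}\label{sub:monodromy}

Let $M$ be the zero-surgery on $K(\T)$. Each branch $e$ is itself a cabling forest, and $M$ contains a copy $X_e$ of the exterior of the knot $K(e)$. Denote by $\mu_e$ and $\lambda_e$ its meridian and its longitude. The tori $\partial X_e$ cut $M$ into the following pieces:
\begin{itemize}
\item[$\triangleright$] a cable space or a torus knot exterior for each cable vertex;
\item[$\triangleright$] the exterior of $E$ for each figure-eight vertex;
\item[$\triangleright$] the product of a planar surface and a meridian for each composite branch, and one more such product, adjacent to all the roots.
\end{itemize}
Fix an integer $w\geq1$, and let $\varepsilon\in H^1(M;\Z)$ take the value $w$ on the meridian of $K(\T)$. Put $w_e=\varepsilon(\mu_e)$, and notice that $\varepsilon(\lambda_e)=0$. Then $w_e=w$ for the roots, $w_e=p_vw_v$ for the inner branch of $v$, and a composite branch has the same $w_e$ as its roots. Therefore,
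\begin{equation}\label{eq:levels}
\text{$e\subsetneq f$ implies $w_e>w_f$, unless $f$ is composite and $e$ is one of its roots.}
\end{equation}

The next lemma is a special case of the description of the monodromy given in \cite{EisenbudNeumann}. We include a proof in order to fix the coefficients.

\begin{lemma}\label{lemma:monodromy}
The class $\varepsilon$ is represented by a fibration $M\to\mathbb{S}^1$, whose fibre $\Sigma$ and monodromy $\phi$ have the following properties.
\begin{enumerate}[(1)]
\item The surface $\Sigma_e=\Sigma\cap X_e$ consists of $w_e$ copies of the fibre of $K(e)$. They are cyclically permuted by $\phi$, and $\phi^{w_e}$ acts on each of them as the monodromy of $K(e)$.
\item If $v$ is a figure-eight vertex, then on each component of $\Sigma_v$ we have $\phi^{w_v}=\iota^2$, where $\iota$ reverses the orientation and $\iota^2$ is the identity near the boundary. We call these components the \emph{figure-eight fibres}.
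\item There is $m>0$ such that $\phi^m$ is the identity outside the figure-eight fibres and outside disjoint exterior collars of the curves in the $\partial\Sigma_e$. On the collar of each curve of $\partial\Sigma_e$, it is the power $m\delta_e/w_e$ of a Dehn twist whose handedness does not depend on the curve.
\end{enumerate}
\end{lemma}
\begin{proof}
We construct a closed $1$-form representing $\varepsilon$, and a vector field on which this form takes the value $1$. The form defines the fibration, and $\phi$ is the time-one map of the flow.

The exterior of $E$ is the mapping torus of $\iota^2$, where $\iota$ is the diffeomorphism of the punctured torus given by $\left(\begin{smallmatrix}1&1\\1&0\end{smallmatrix}\right)$, isotoped to a reflection near the boundary. On this piece we use the rescaled suspension flow. The map $\iota$ induces an orientation-reversing symmetry of the piece, which preserves exactly two boundary slopes. By \cite{GordonLuecke} these are the meridian and the longitude. The slope of the flow is preserved, so it is the meridian.

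The other pieces carry circle actions. On the piece of a cable vertex $v$, the orbits represent $p_vq_v\mu+\lambda$ on the outer boundary and $q_v\mu+p_v\lambda$ on the inner one. On the product pieces they are meridians. In all cases $\varepsilon$ does not vanish on the orbits. We take a closed form representing $\varepsilon$ which is linear near the boundary, average it over the action, and rescale the generating vector field.

Give each $X_e$ an exterior collar. In linear coordinates, the vector fields on the inner and on the outer side of this collar are
\[ \frac{1}{w_e}(\partial_\mu+a_e\partial_\lambda)\qquad\text{and}\qquad \frac{1}{w_e}(\partial_\mu+b_e\partial_\lambda),\]
and we interpolate between them. The statement follows, with $m$ a common multiple of all the numbers $w_e$ and $w_vp_vq_v$.
\end{proof}

Let $A=H^1(\Sigma;\Q)$, equipped with the intersection form and with the isometry $t=\phi^*$. Suppose that $S$ is a union of disjoint components of the surfaces $\Sigma_e$. Since each component has connected boundary, $A_S=H^1(S,\partial S;\Q)$ is a symplectic subspace of $A$. Disjoint surfaces give orthogonal subspaces, and nested surfaces give nested subspaces. The product pieces meet $\Sigma$ in planar surfaces, which contribute nothing to $A$.

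\begin{defin}\label{def:forms}
Let $L\subset A$ be a Lagrangian. For a symplectic subspace $X\subset A$, we denote by $\omega_X$ the skew-symmetric form on $L$ obtained by pulling back the intersection form along the orthogonal projection $L\to X$. We write $\omega_S$ for $\omega_{A_S}$.

Given an integer $d\geq1$, a \emph{block of type $e$} is the union of an orbit of $\phi^d$ on the components of $\Sigma_e$. There are $d_e=\gcd(d,w_e)$ blocks of type $e$, and each one has $k_e=w_e/d_e$ components.
\end{defin}

We denote blocks by bold letters, and their types by the corresponding plain letters. Two blocks are always nested or disjoint.

\section{An obstruction to sliceness}\label{sec:obstruction}

Throughout this section $K(\T)$ bounds a locally flat disk in a rational homology ball $W$. The disk has a normal bundle (\cite{FreedmanQuinn}). Its exterior $V$ has boundary $M$ and the rational homology of a circle. Let $\varepsilon$ be the generator of $H^1(V;\Z)$ which is positive on the meridian, and let $w$ be its value there. We use the notation of Subsection \ref{sub:monodromy} for this $w$. Finally, we fix an integer $d$ such that
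\begin{equation}\label{eq:d}
d=1,\quad\text{or else $W$ is a $\Z/2$-homology ball and $d$ is a power of $2$.}
\end{equation}
In the second case the meridian generates $H_1(V;\F_2)$, so $w$ is odd. Hence, we always have $\gcd(d,w)=1$. The aim of the section is to prove the following theorem.

\begin{teo}\label{teo:obstruction}
There is a $t$-invariant Lagrangian $L\subset A$ such that, for each non-zero skew-symmetric form $\omega$ on $L$,
\[ \sum_{\be\,:\ \omega_{\be}=\pm k_e\omega}\frac{\delta_e}{d_e}=0,\]
where $\be$ runs over the blocks.
\end{teo}

\subsection{A signature computation}

Let $\ell$ be an odd prime, and let $C$ be a cyclic group of order $\ell$ with generator $g$. Suppose that $C$ acts freely on a closed oriented surface $S$, preserving the orientation. By a \emph{multitwist} we mean a $C$-equivariant diffeomorphism of $S$ which is the identity outside an invariant family of disjoint annuli $\gamma\cong\mathbb{S}^1\times[0,1]$, and is the standard $n_\gamma$-fold Dehn twist on $\gamma$. We require that $C$ acts by rotations on each annulus that it preserves.

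\begin{prop}\label{prop:signature}
Let $Y$ be a compact oriented topological $4$-manifold, with a free orientation-preserving action of $C$ and an invariant map $Y\to\mathbb{S}^1$. Assume that the rational homology of the corresponding infinite cyclic cover is finite-dimensional. Assume also that $\partial Y$, with its action and its map to $\mathbb{S}^1$, is the mapping torus of a multitwist. For $j\in\F_\ell^\times$, let $N(j)$ be the sum of the $n_\gamma$ over the annuli which $g$ preserves and rotates through $\pm2\pi j/\ell$. Then $N(j)=0$ for each $j$.
\end{prop}
\begin{proof}
Let $Y_r$ be the $r$-fold cyclic cover of $Y$, with deck transformation $\sigma$. The group $H=C\times\langle\sigma\rangle$ acts freely on it. Put $z=e^{2\pi i/r}$, and denote the $z$-eigenspace of $\sigma$ by a subscript $z$. If $r$ is large, then $z$ is not an eigenvalue on the homology of the infinite cyclic cover. For such an $r$ the Wang sequence gives $H_*(Y_r;\CC)_z=0$.

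We fill $\partial Y_r$ with an achiral Lefschetz fibration $Z$ over the disk. For each annulus $\gamma$ take a polynomial $f_\gamma$ of degree $|n_\gamma|$, depending only on $|n_\gamma|$, with distinct roots in the punctured open unit disk. Set
\[ Z_\gamma=\left\{(x,y,s)\in\CC^2\times \mathbb{D}^2\ :\ xy=f_\gamma(s^r),\ \left||x|^2-|y|^2\right|\leq 1\right\}.\]
The projection to $s$ is a Lefschetz fibration with annular fibres and $r|n_\gamma|$ critical points. Its horizontal boundary is trivialized by $\arg x$ and $-\arg y$, and its monodromy is the $r|n_\gamma|$-fold Dehn twist. Let $\eta_\gamma=\pm1$ be the sign of $n_\gamma$. We give $Z_\gamma$ the complex orientation if $\eta_\gamma=1$, and the opposite one otherwise. Then $Z$ is obtained by gluing the $Z_\gamma$ to $(S\setminus\bigcup\gamma)\times\mathbb{D}^2$.

The group $H$ acts on $Z$. The element $\sigma$ rotates the coordinate $s$, and the rotation of an annulus by $\xi\in\mathbb{S}^1$ extends to $Z_\gamma$ as $(x,y,s)\mapsto(\xi x,\xi^{-1}y,s)$. By construction $\partial Z$ is equivariantly diffeomorphic to $\partial Y_r$. Thus $X=Z\cup Y_r$ is a closed $H$-manifold, which we orient as $Z$.

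Fix $b\in\F_\ell^\times$. We compute in two ways the equivariant signature $\sign_z(g^b)$ of $g^b$ on $H_2(X;\CC)_z$. By Mayer-Vietoris, this space is the orthogonal sum of the spaces $H_2(Z_\gamma;\CC)_z$. If $n_\gamma\neq0$, then $Z_\gamma$ is the Milnor fibre of a singularity of type $A$. Hence its intersection form is definite, of sign $-\eta_\gamma$. As a representation of $\sigma$, the space $H_2(Z_\gamma;\CC)$ is the reduced $H_0$ of the set of critical values, so $H_2(Z_\gamma;\CC)_z$ has dimension $|n_\gamma|$. If $C$ preserves $\gamma$, it acts on $Z_\gamma$ through a circle action, and so trivially in homology. Therefore
\[ \sign_z(g^b)=-\sum_{\gamma\,:\ g\gamma=\gamma}n_\gamma.\]

On the other hand, we have
\[ \sign_z(g^b)=\frac1r\sum_{k=0}^{r-1}z^{-k}\sign(g^b\sigma^k,X).\]
The $G$-signature theorem (\cite{AtiyahSinger}) says that, if an element has only isolated fixed points, with rotation angles $(\alpha,\beta)$, then its equivariant signature is $-\sum\cot(\alpha/2)\cot(\beta/2)$. It applies to $X$ although $Y_r$ may not be smooth. Indeed, a multiple of $\partial Y_r$ bounds a smooth free $H$-manifold, because $\Omega_3(BH)$ is finite. By Novikov additivity it is then enough to know that non-trivial elements have signature zero on closed topological $4$-manifolds with a free action. This holds since $\Omega_4^{top}(BH)\otimes\Q=\Omega_4^{top}\otimes\Q$.

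For $k\neq0$ the element $g^b\sigma^k$ has no fixed points: they would lie over $s=0$, where $\sigma$ acts trivially and $C$ acts freely. The fixed points of $g^b$ are the critical points in the invariant $Z_\gamma$. If $g$ rotates $\gamma$ through $2\pi j_\gamma/\ell$, each of them contributes $\eta_\gamma\cot^2(\pi bj_\gamma/\ell)$. So
\[ \sign_z(g^b)=\sum_{\gamma\,:\ g\gamma=\gamma}n_\gamma\cot^2(\pi bj_\gamma/\ell).\]
Comparing the two expressions, we obtain
\begin{equation}\label{eq:csc}
\sum_{j\in\F_\ell^\times}N(j)\csc^2(\pi bj/\ell)=0\qquad\text{for each } b\in\F_\ell^\times.
\end{equation}

Let $\chi$ be an even character of $\F_\ell^\times$. From $\pi^2\csc^2(\pi x)=\sum_{n\in\Z}(x+n)^{-2}$ and the Euler product we get
\[ \sum_{b\in\F_\ell^\times}\chi(b)\csc^2(\pi b/\ell)=\frac{2\ell^2}{\pi^2}\sum_{n\geq1}\frac{\chi(n)}{n^2}\neq0.\]
Multiplying \eqref{eq:csc} by $\chi(b)$ and summing over $b$, we find that $\sum_jN(j)\overline{\chi}(j)=0$. The function $N$ is even, and so it vanishes.
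\end{proof}

\subsection{The infinite cyclic cover}

Let $\widetilde V$ be the infinite cyclic cover of $V$. Its boundary is $\Sigma\times\R$, and a generator of the deck group acts on $A$ as $t$. We write $t$ also for its action on the (co)homology of $\widetilde V$. Define $L$ as the image of the restriction $H^1(\widetilde V;\Q)\to A$.

\begin{lemma}\label{lemma:cover}
The following statements hold.
\begin{enumerate}[(1)]
\item The space $H^*(\widetilde V;\Q)$ is finite-dimensional, and $t^d-1$ is invertible on $H^2(\widetilde V;\Q)$.
\item The subspace $L$ is a $t$-invariant Lagrangian.
\item For each figure-eight fibre $P$, the map $H_1(P;\Q)\to H_1(\widetilde V;\Q)$ is injective.
\end{enumerate}
\end{lemma}
\begin{proof}
The first two statements are standard (cf.\ \cite{Milnor, CassonGordon}). By the Wang sequence, $t-1$ is surjective on $H_i(\widetilde V;\Q)$ for $i>0$. These are finitely generated $\Q[t^{\pm1}]$-modules, so they are finite-dimensional and $t-1$ is bijective. If $W$ is a $\Z/2$-homology ball the same is true over $\F_2$, where $t^d-1=(t-1)^d$. Then the $d$-fold cyclic cover of $V$ has no second homology over $\F_2$, and hence none over $\Q$. The Wang sequence of this cover gives (1).

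The class of $\Sigma$ in $H_2(\widetilde V;\Q)$ is fixed by $t$, so it vanishes and $L$ is isotropic. Poincar\'e duality and universal coefficients over $\Q[t^{\pm1}]$ give $\dim H^i(\widetilde V,\partial\widetilde V)=\dim H^{3-i}(\widetilde V)$. Thus the dimensions in the long exact sequence of $(\widetilde V,\partial\widetilde V)$ are symmetric about the term $A$. It follows that $\dim L=\dim A/L$, which proves (2).

The kernel of $H_1(\Sigma;\Q)\to H_1(\widetilde V;\Q)$ is the annihilator of $L$, so it is isotropic. Its intersection with $H_1(P;\Q)$ has dimension at most one, and is invariant under the monodromy of $E$. This monodromy has no rational eigenvectors, and (3) follows.
\end{proof}

\subsection{Heisenberg covers}

\begin{proof}[Proof of Theorem \ref{teo:obstruction}]
Fix $\omega\neq0$. We construct a finite cover of $V$ which distinguishes the blocks in the statement from the other ones, and then we apply Proposition \ref{prop:signature}.

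\smallskip\noindent\emph{Step 1: a tensor with vanishing cup product.}
There are finitely many blocks. Hence we can choose $x,y\in L$ such that $\omega(x,y)\neq0$, and such that $\omega_\be(x,y)=\pm k_e\omega(x,y)$ only if $\omega_\be=\pm k_e\omega$. Lift $x$ and $y$ to $H^1(\widetilde V;\Q)$. Let
\[\Theta\in H^1(\widetilde V;\Q)\otimes H^1(\widetilde V;\Q)\]
be the component of the product of the two lifts in the generalized $1$-eigenspace of $t^d$, for the diagonal action. The cup product is equivariant, so by Lemma \ref{lemma:cover}(1) it sends $\Theta$ to zero.

Let $S$ be a component of a block $\be$, and regard $\omega_S$ as a linear functional on the tensor product. It is fixed by $t^{dk_e}$, and its average under the powers of $t^d$ is $\omega_\be/k_e$. Over $\CC$, the difference $\omega_S-\omega_\be/k_e$ is a sum of eigenvectors of $t^d$ with eigenvalues other than $1$, so it vanishes on $\Theta$. The average vanishes on the generalized eigenspaces which do not correspond to $1$. Therefore
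\begin{equation}\label{eq:average}
\omega_S(\Theta)=\frac{\omega_\be(x,y)}{k_e}.
\end{equation}

\smallskip\noindent\emph{Step 2: reduction modulo a prime.}
Each $H_i(\widetilde V;\Z)$ is a finitely generated $\Z[t^{\pm1}]$-module, and is annihilated by a non-zero polynomial. So, for a ring $\Lambda$ obtained from $\Z$ by inverting finitely many primes, $H_*(\widetilde V;\Lambda)$ is finitely generated and free over $\Lambda$, and $\Theta$ is defined over $\Lambda$. Choose an odd prime $\ell$ which is not invertible in $\Lambda$, and is so large that the following conditions hold:
\begin{itemize}
\item[$\triangleright$] reduction modulo $\ell$ is defined and injective on the finite set made of $0$, $\pm\omega(x,y)$ and the numbers \eqref{eq:average};
\item[$\triangleright$] the maps in Lemma \ref{lemma:cover}(3) are injective over $\F_\ell$.
\end{itemize}
Then $\Theta$ is a bilinear form on $U=H_1(\widetilde V;\F_\ell)$. Let $G$ be the set $U\times\F_\ell$ with the product
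\[ (u,s)(u',s')=(u+u',\,s+s'+\Theta(u,u')).\]
This is a finite group of exponent $\ell$, and a central extension of $U$ by $C=\F_\ell$. The pull-back of the extension class to $H^2(\pi_1\widetilde V;\F_\ell)\subset H^2(\widetilde V;\F_\ell)$ is the image of $\Theta$ under the cup product, which is zero. Thus the Hurewicz map lifts to a homomorphism $h\colon\pi_1\widetilde V\to G$.

The commutator of $(u,s)$ and $(u',s')$ is $\Theta(u,u')-\Theta(u',u)\in C$. The curve $\partial S$ is the product of the commutators of a symplectic basis of $S$, and so
\begin{equation}\label{eq:holonomy}
h(\partial S)=\omega_S(\Theta)\in C.
\end{equation}

\smallskip\noindent\emph{Step 3: a compact cover.}
Let $\widehat V\to\widetilde V$ be the principal $G$-bundle given by $h$, and let $\widehat\Sigma$ be its restriction to $\Sigma$. Since $U$ is finite, there are only finitely many homomorphisms from $\pi_1\widetilde V$ to $G$. Hence, for some positive multiple $n$ of $m$, the deck transformation $t^n$ lifts to an automorphism of the bundle. The quotient $Y_0$ of $\widehat V$ by this automorphism is compact. It has a free action of $G$, and an invariant map to $\mathbb{S}^1$ whose infinite cyclic cover is $\widehat V$. Its boundary is the mapping torus of a $G$-equivariant lift $\psi\colon\widehat\Sigma\to\widehat\Sigma$ of $\phi^n$. The group $G$ has exponent $\ell$. So, after replacing the automorphism with its $\ell$-th power, we may assume that $\psi$ is the identity over the complement of the interiors of the collars and of the figure-eight fibres.

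The module $\F_\ell[G]$ has a finite filtration with trivial quotients, so $H_*(\widehat V;\F_\ell)$ is finite-dimensional. In other words, a finite free $\Z[t^{\pm n}]$-complex which computes $H_*(\widehat V)$ is acyclic over the field $\F_\ell(t^n)$. It is then acyclic over $\Q(t^n)$, and $H_*(\widehat V;\Q)$ is finite-dimensional.

Consider a component $S$ of $\Sigma_e$. If $h(\partial S)=0$, then $C$ freely permutes the annuli which lie over the collar of $\partial S$. If $h(\partial S)=s\neq0$, there are $|G|/\ell$ such annuli, and $C$ preserves each of them. In this case the generator $g=1$ of $C$ rotates them through $\pm2\pi s^{-1}/\ell$, where the inverse is taken in $\F_\ell$. Moreover, $\psi$ twists each of them $n\delta_e/(\ell w_e)$ times.

\smallskip\noindent\emph{Step 4: the figure-eight pieces cancel.}
Let $P$ be a figure-eight fibre, and $\widehat P\subset\widehat\Sigma$ its preimage. We claim that $\iota$ lifts to a diffeomorphism $\widehat\iota$ of $\widehat P$ such that
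\[ \widehat\iota\,\psi=\psi\,\widehat\iota\qquad\text{and}\qquad \widehat\iota\, g=g^{-1}\,\widehat\iota.\]
The group $Q=h(\pi_1P)$ has two generators, whose images in $U$ are linearly independent. If $h(\partial P)=0$, then $Q\cong\F_\ell^2$ and $Q\cap C$ is trivial. Otherwise $Q$ is the free two-step nilpotent group of exponent $\ell$ on two generators, and its centre is $C$. In both cases the kernel of $\pi_1P\to Q$ is characteristic, so $\iota$ lifts to each component of $\widehat P$.

In the first case $C$ permutes the components freely. We choose a lift on one component in each orbit, and extend it by the rule $\widehat\iota g=g^{-1}\widehat\iota$. In the second case $C$ acts on each component as the group of deck transformations generated by $\partial P$. Since $\iota$ reverses $\partial P$, the rule holds for any lift which preserves the components. Finally, $\psi$ and $\widehat\iota\,\psi\,\widehat\iota^{-1}$ are lifts of the same power of $\iota^2$, and both are the identity on $\partial\widehat P$. Hence they coincide, and the claim is proved.

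The maps $\widehat\iota$ define an orientation-reversing diffeomorphism of the part of $\partial Y_0$ which lies over the figure-eight pieces, compatible with the projection to $\mathbb{S}^1$. Use it to glue two copies of $Y_0$ along this part, and call the result $Y$. If there are no figure-eight vertices, $Y$ is just the disjoint union. The orientations of the two copies fit together. Let $g$ act as $g$ on the first copy and as $g^{-1}$ on the second one. This defines a free action of $C$ on $Y$, and $\partial Y$ is the mapping torus of a multitwist. By Mayer-Vietoris, the infinite cyclic cover of $Y$ has finite-dimensional rational homology.

\smallskip\noindent\emph{Step 5: conclusion.}
Apply Proposition \ref{prop:signature} to $Y$, with $j$ the inverse of $\omega(x,y)$ in $\F_\ell$. The two copies of $Y_0$ give the same contribution to $N(j)$. By Step 3, we obtain that the sum of the numbers $\delta_e/w_e$ vanishes, where the sum runs over all branches $e$ and all components $S$ of $\Sigma_e$ with $h(\partial S)=\pm\omega(x,y)$. By \eqref{eq:average}, \eqref{eq:holonomy} and the choices of $x$, $y$ and $\ell$, these are exactly the components of the blocks with $\omega_\be=\pm k_e\omega$. Each block has $k_e=w_e/d_e$ components, and the statement follows.
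\end{proof}

\section{Lagrangians and reduced forests}\label{sec:proof}

In this section we prove Theorem \ref{teo:main}, by showing that the equations in Theorem \ref{teo:obstruction} have no solution when the forest is reduced.

\subsection{Some linear algebra}

The forms in Definition \ref{def:forms} can be proportional only in a very restricted way.

\begin{lemma}\label{lemma:linear}
Let $L\subset A$ be a Lagrangian, and let $X$, $Y$ and $Z$ be symplectic subspaces of $A$.
\begin{enumerate}[(1)]
\item If $\omega_X=0$, then $L\cap X$ is a Lagrangian of $X$, and $L=(L\cap X)\oplus(L\cap X^\perp)$.
\item Suppose that $\omega_X=\kappa\,\omega_Y\neq0$. If $X\perp Y$ then $\kappa=-1$, and if $X\subset Y$ then $\kappa=1$.
\item Suppose that $\omega_X=0$, that $Y\subset X$, and that either $Z\perp X$ or $Z\supset X$. If $\omega_Y$ is a multiple of $\omega_Z$, then $\omega_Y=0$.
\end{enumerate}
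\end{lemma}
\begin{proof}
Let $L_X$ be the projection of $L$ to $X$. The orthogonal of $L_X$ in $X$ is $L^\perp\cap X=L\cap X$, which is contained in $L_X$. Thus $2\dim L_X\geq\dim X$. Equality holds if and only if $L_X=L\cap X$, which in turn is equivalent to $\omega_X=0$. This proves (1).

Assume that $X\perp Y$ in (2). Multiply the form of $Y$ by $-\kappa$. This gives a new symplectic form on $X\oplus Y$, for which $L_{X\oplus Y}$ is isotropic. So $2\dim L_{X\oplus Y}\leq\dim(X\oplus Y)$. By the previous paragraph $\omega_X+\omega_Y=0$, that is, $\kappa=-1$. If $X\subset Y$ we apply this to $X$ and $Y^\perp$, using $\omega_{Y^\perp}=-\omega_Y$.

In (3), the form $\omega_Z$ vanishes on $L\cap X$, and hence so does $\omega_Y$. By (1), the form $\omega_Y$ is pulled back from $L\cap X$, and so it is zero.
\end{proof}

We also need the Fox-Milnor condition: if an isometry with integral characteristic polynomial has an invariant rational Lagrangian, then this polynomial is $\pm t^{\deg f}f(t)f(t^{-1})$, for some $f\in\Z[t]$.

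\begin{lemma}\label{lemma:leaves}
Let $L\subset A$ be a $t$-invariant Lagrangian, and let $\bu$ and $\bv$ be blocks whose types are leaves.
\begin{enumerate}[(1)]
\item If $u$ is a cable vertex, or if $k_u$ is odd, then $\omega_\bu\neq0$.
\item Suppose that $u$ and $v$ are distinct cable vertices, with $w_u=w_v$ and $p_uq_u=-p_vq_v$. If $\omega_\bu+\omega_\bv=0$, then $(p_u,q_u)=(p_v,-q_v)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a cable leaf $u$, the characteristic polynomial of $t$ on $A_{\Sigma_u}$ is $\Delta_{K(u)}(t^{w_u})$. It is a non-empty product of distinct cyclotomic polynomials. A product of cyclotomic polynomials satisfies the Fox-Milnor condition only if it is a square.

If $\omega_\bu=0$, then summing over the translates of $\bu$ under $\phi$ we get $\omega_{\Sigma_u}=0$. By Lemma \ref{lemma:linear}(1) there is an invariant Lagrangian in $A_{\Sigma_u}$, which is impossible. In the same way, under the hypotheses of (2) there is an invariant Lagrangian in $A_{\Sigma_u}\oplus A_{\Sigma_v}$. So the two polynomials are equal, and their degrees give $(p_u-1)(|q_u|-1)=(p_v-1)(|q_v|-1)$. Thus the pairs $p_u<|q_u|$ and $p_v<|q_v|$ have the same sum and the same product, which proves (2).

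Finally, let $u$ be a figure-eight vertex. The characteristic polynomial of $t^{d_u}$ on $A_\bu$ is $\Delta_E(t^{k_u})$. If $k_u$ is odd, its value at $-1$ is $\pm5$, and the Fox-Milnor condition fails.
\end{proof}

\subsection{Pairing the blocks}

\begin{proof}[Proof of Theorem \ref{teo:main}]
Suppose that there is a disk as in the statement. If $\T$ has no figure-eight vertices take $d=1$. Otherwise, take for $d$ a power of $2$ so large that every $k_e$ is odd. Then \eqref{eq:d} holds, and Theorem \ref{teo:obstruction} gives a Lagrangian $L$. By Lemma \ref{lemma:leaves}(1), the blocks whose type is a leaf have non-zero forms.

A \emph{family} is a non-empty set of roots, or a non-empty set of children of one vertex. Its \emph{size} is the total number of vertices in the prime branches of its members. A \emph{lift} of a family of children of $v$ is defined by choosing a block whose type is the inner branch of $v$. This block contains exactly one block of each member of the family, and the lift is their union. Each root has exactly one block, because $\gcd(d,w)=1$, and the lift of a family of roots is the union of their blocks. The lifts of a family are permuted transitively by $\phi$. We say that the family is \emph{closed} if the forms of its lifts vanish.

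The family of all the roots is closed, since $L$ is isotropic. Choose a closed family $\mathcal{F}$ of minimal size, and a lift $\mathbf{F}$ of it. Let $\B$ be the set of the blocks which are proper subsets of $\mathbf{F}$, and let $\B^*\subset\B$ consist of those with non-zero twist. The form of a block in $\B$ is the form of a lift of a smaller family, so it is not zero. The family $\mathcal{F}$ is not a single leaf. It does not consist of two or more figure-eight vertices either, because $\T$ is reduced. By Remark \ref{rem:twist}, it follows that $\B^*$ is not empty.

\smallskip\noindent\emph{Step 1: each block in $\B^*$ has a partner.}
Let $\be\in\B$, and let $\bff\neq\be$ be a block such that
\begin{equation}\label{eq:related}
\omega_\bff/k_f=\pm\,\omega_\be/k_e.
\end{equation}
A block which is not in $\B$ either contains $\mathbf{F}$ or is disjoint from it. So $\bff\in\B$, by Lemma \ref{lemma:linear}(3). By Lemma \ref{lemma:linear}(2), we have $\omega_\bff=\omega_\be$ if the two blocks are nested, and $\omega_\bff=-\omega_\be$ if they are disjoint. In particular $k_e=k_f$.

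The same lemma shows that the $d_e$ blocks of type $e$ have pairwise different forms. These forms are cyclically permuted by $t$, so $d_e$ is the period of $\omega_\be$ under $t$. The same holds for $\bff$. Hence $d_e=d_f$, and $w_e=w_f$.

If the two blocks were nested, then by \eqref{eq:levels} one type would be composite and the other would be one of its roots. The two forms being equal, the remaining roots would be a closed family smaller than $\mathcal{F}$. Thus $\be$ and $\bff$ are disjoint, and $\omega_\bff=-\omega_\be$. Three non-zero forms cannot be pairwise opposite, so at most one block $\bff\neq\be$ satisfies \eqref{eq:related}.

Now let $\be\in\B^*$, and apply Theorem \ref{teo:obstruction} with $\omega=\omega_\be/k_e$. Since $\delta_e\neq0$, the sum has exactly two terms. We obtain an involution $\be\mapsto\be'$ of $\B^*$ such that
\begin{equation}\label{eq:partner}
\be\cap\be'=\emptyset,\qquad \omega_{\be'}=-\omega_\be,\qquad w_{e'}=w_e,\qquad \delta_{e'}=-\delta_e.
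\end{equation}
We call $\be'$ the \emph{partner} of $\be$. From Lemma \ref{lemma:linear}(3), with $X=A_{\bff\cup\bff'}$, we get that
\begin{equation}\label{eq:nested}
\text{if $\be\subset\bff$ are in $\B^*$, then $\be'$ meets $\bff$ or $\bff'$.}
\end{equation}

\smallskip\noindent\emph{Step 2: the family $\mathcal{F}$ has two members, which are partners.}
Let $\be\in\B^*$. Let $\bff_1$ be the largest block which contains $\be$ and is disjoint from $\be'$. Define $\bff_2$ in the same way, exchanging $\be$ and $\be'$. The blocks $\bff_1$ and $\bff_2$ are disjoint, belong to $\B$, and are strictly contained in the same blocks. There are two possibilities.
\begin{enumerate}[(a)]
\item The smallest block containing both has a vertex $v$ as its type. Then $f_1=f_2$ is the inner branch of $v$.
\item The smallest block containing both is of composite type, or there is no such block. Then $f_1$ and $f_2$ are siblings, and $\bff_1\cup\bff_2$ is a lift of the family $\{f_1,f_2\}$.
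\end{enumerate}
In both cases $w_{f_1}=w_{f_2}$. Moreover $\bff_1\in\B^*$, because a block with zero twist contains no other block. By \eqref{eq:nested}, the block $\bff_1'$ meets $\be'$, and hence it meets $\bff_2$. It is disjoint from $\bff_1$, and so $\bff_1'\subset\bff_2$. By \eqref{eq:levels}, either $\bff_1'=\bff_2$, or $f_2$ is composite and the type of $\bff_1'$ is one of its roots $u$.

In case (a), the equation $\delta_{f_1'}=-\delta_{f_1}$ then reads either $\delta_{f_1}=0$ or $a_u=b_{f_1}$. Both are excluded by Remark \ref{rem:twist}. So we are in case (b), and $\bff_1'=\bff_2$. The family $\{f_1,f_2\}$ is therefore closed, and by minimality it is $\mathcal{F}$.

This argument applies to every $\be\in\B^*$. Hence $\mathbf{F}=\bff_1\cup\bff_2$, and the involution exchanges the blocks of $\B^*$ contained in $\bff_1$ with those contained in $\bff_2$. Now \eqref{eq:nested} says that
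\begin{equation}\label{eq:meet}
\text{two blocks in $\B^*$ meet if and only if their partners meet.}
\end{equation}

\smallskip\noindent\emph{Step 3: the two trees are opposite.}
We prove the following claim: \emph{if $\bu\in\B^*$ and $\bv=\bu'$ are of prime type, and $b_v=-b_u$, then the trees $u$ and $v$ are opposite}. The proof is by induction on the number of vertices of $u$.

By \eqref{eq:partner} we have $a_v=-a_u$. If this number is zero, then both are figure-eight vertices and we are done. Otherwise both are cable vertices, and $p_uq_u=-p_vq_v$. The blocks strictly contained in $\bu$ are those which meet $\bu$ and have $w_e>w_u$. By \eqref{eq:partner} and \eqref{eq:meet}, the involution matches the blocks of $\B^*$ strictly contained in $\bu$ with those strictly contained in $\bv$. Inner branches have non-zero twist, so $u$ is a leaf if and only if $v$ is. In this case the claim is Lemma \ref{lemma:leaves}(2).

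Suppose that $u$ and $v$ are not leaves. The least value of $w_e$ on the blocks of $\B^*$ strictly contained in $\bu$ is $p_uw_u$, and similarly for $\bv$. Hence $p_u=p_v$ and $q_u=-q_v$. Call \emph{shallow} the blocks of $\B^*$, in $\bu$ or in $\bv$, which attain this least value. The maximal shallow blocks are those whose type is the inner branch of $u$ or of $v$. They are pairwise disjoint, and each shallow block lies in one of them. Fix a maximal shallow block $\bff\subset\bu$, and let $\bg\subset\bv$ be the maximal one containing $\bff'$. By \eqref{eq:meet}, the involution matches the shallow blocks in $\bff$ with the shallow blocks in $\bg$.

If $u$ has only one child, then $\bff$ is the only shallow block in $\bff$. Otherwise, the shallow blocks in $\bff$ are $\bff$ itself and one block for each child which is a cable vertex. There is at least one such child, since a reduced forest has no two figure-eight siblings. The same holds for $v$. So $u$ has only one child if and only if $v$ does. In that case $\bff'=\bg$ and $b_g=-b_f$, and we conclude by the inductive hypothesis.

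In the remaining case $f$ and $g$ are composite. Since $\delta_f=-p_u/q_u$, Remark \ref{rem:twist} shows that $\bff'$ is not the block of a child of $v$. So $\bff'=\bg$, and the involution matches the cable children of $u$ with those of $v$. All these children have $b=0$, so the matched trees are opposite by induction. Their forms cancel in the equation $\omega_\bff+\omega_\bg=0$, and only the forms of the figure-eight children are left. These forms are non-zero, and there is at most one on each side. Thus $u$ has a figure-eight child if and only if $v$ does, and the claim is proved.

Finally, $b_{f_1}=b_{f_2}=0$. By the claim, the siblings $f_1$ and $f_2$ are the roots of opposite trees. This contradicts the hypothesis that $\T$ is reduced.
\end{proof}

\section{Applications}

We now deduce the other statements in the introduction, together with two further consequences.

\subsection{The classification}

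\begin{proof}[Proof of Theorem \ref{teo:classification}]
Let $K\in\mathcal{G}$, and let $\T$ be given by Lemma \ref{lemma:reduction}. If $K$ is topologically slice, then $\T$ is empty by Theorem \ref{teo:main}. Hence $K$ is ribbon.

Suppose that $\T_0$ and $\T_1$ are reduced, and that their knots are topologically concordant. Take the union of $\T_0$ and of the opposite of $\T_1$. Delete pairs of opposite components for as long as possible; each pair has one tree from each forest. The result is a reduced forest whose knot is topologically slice, so it is empty. Thus $\T_0=\T_1$.

A tree whose root is a cable vertex is different from its opposite, and exactly one of the two has $q>0$ at the root. A reduced forest is therefore the same thing as an integral combination of reduced trees with $q>0$ at the root, together with at most one figure-eight root. Since $E\#E$ is slice, the last assertion follows.
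\end{proof}

\begin{cor}
If two knots in $\mathcal{G}$ are topologically concordant, then all their smooth concordance invariants agree. In particular, they have the same slice-torus invariants $\nu$, and the same functions $F_\nu$ and $\overline{F}_\nu$ defined through twisted Whitehead doubles in \cite{LivingstonNaik, CavalloCollari}.\qed
\end{cor}

\subsection{Algebraic knots and cables}

\begin{proof}[Proof of Theorem \ref{teo:rudolph}]
A non-trivial iterated torus knot is described by a path of cable vertices, and a path is reduced. So, up to mirror image, it belongs to the basis in Theorem \ref{teo:classification}. Algebraic knots are non-trivial iterated torus knots with positive parameters (\cite{EisenbudNeumann}), so they are distinct elements of this basis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:eight}]
The knots $E_{p,q}$ with $q\geq1$ are distinct elements of the same basis. The knots $E_{p,1}$ bound smooth disks in a rational homology ball (\cite{Kawauchi, ALevine}).
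\end{proof}

A forest with positive labels and no figure-eight vertices is automatically reduced. This proves the following case of Baker's conjecture that concordant tight fibred knots are isotopic (\cite{Baker}).

\begin{cor}
Let $K_0$ and $K_1$ be obtained from the unknot by connected sums and by cablings with $q>0$. If $K_0$ and $K_1$ are topologically concordant, then they are isotopic.\qed
\end{cor}

\section{An example: the $(2,1)$-cable of the figure-eight knot}

For $E_{2,1}$ the arguments of Section \ref{sec:proof} are not needed, and it is instructive to apply Theorem \ref{teo:obstruction} directly. The forest has a root with label $(2,1)$ and a figure-eight vertex $v$, with $\delta_v=-2$. Suppose that the knot is topologically slice, so that $w=1$, and take $d=2$. The fibre $\Sigma$ has genus two, and $\phi$ exchanges the two figure-eight fibres $P_1$ and $P_2$. Each of them is a block.

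The block of the root has zero form, and $\omega_{P_1}+\omega_{P_2}=0$. If $\omega_{P_1}$ were zero, then $L\cap A_{P_1}$ would be a rational eigenline of the monodromy of $E$. Hence we can take $\omega=\omega_{P_1}$, and the sum in Theorem \ref{teo:obstruction} is
\[ \frac{-2}{2}+\frac{-2}{2}=-2\neq0.\]

\begin{remark}
For $d=1$ the only block of type $v$ is $P_1\cup P_2$. Its form vanishes, and there is no obstruction. This agrees with the existence of Kawauchi's disk, and explains the two different hypotheses in Theorem \ref{teo:main}.
\end{remark}

\section{Further examples}

Write $T_{p_1,q_1;\ldots;p_n,q_n}$ for the iterated torus knot whose innermost companion is $T_{p_1,q_1}$.

\subsection{The example of Livingston and Melvin}

The positive knots
\[K_0=T_{2,3;2,13}\#T_{2,15}\qquad\text{and}\qquad K_1=T_{2,3;2,15}\#T_{2,13}\]
have genus $15$, so they have the same slice-torus invariants. They are also algebraically concordant (cf.\ \cite{LivingstonMelvin}), and they were distinguished in \cite{HKL} by means of Casson-Gordon invariants. Let us see how our argument runs for $K_0\#-K_1$, with $d=1$. No proper subfamily satisfies the Fox-Milnor condition, so $\mathcal{F}$ would consist of the four roots. Their twists are $1/26$, $1/30$, $-1/30$ and $-1/26$. By \eqref{eq:partner}, the partner of $T_{2,3;2,13}$ would be $-T_{2,13}$. These two roots would form a smaller closed family, which is absurd.

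\subsection{Relations of arbitrary depth}

Fix $n\geq2$ and $p_1,\ldots,p_n\geq2$. For each $i$ choose two different integers $q_i^0$ and $q_i^1$, coprime with $p_i$. If they grow fast enough with $i$, then
\[ K=\sum_{(\epsilon_1,\ldots,\epsilon_n)\in\{0,1\}^n}(-1)^{\epsilon_1+\cdots+\epsilon_n}\,T_{p_1,q_1^{\epsilon_1};\ldots;p_n,q_n^{\epsilon_n}}\]
is a combination of $2^n$ distinct algebraic knots. The genus and the signature function of each summand are sums of terms which involve only one of the $\epsilon_i$. Hence all the slice-torus invariants and all the signatures of $K$ vanish. By Theorem \ref{teo:main}, no non-zero multiple of $K$ bounds a locally flat disk in a rational homology ball.

\smallskip

The only hyperbolic piece we have allowed is the exterior of $E$, whose contribution vanishes because of its symmetry. Our method does not evaluate the contribution of a general hyperbolic piece, and so it leaves the following question open.

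\begin{question}
Let $J$ be an arbitrary knot, and suppose that $J_{p,1}$ is topologically slice for some $p\geq2$. Is $J$ topologically slice?
\end{question}

\end{document}
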